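# Uniqueness and non-uniqueness for non-negative solutions of the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-negative solutions of $\partial_tu=\frac12\partial_x^2u+u^p\dot W+\psi$ on the line, where $\dot W$ is space-time white noise and $\psi\ge0$. We prove three results.

1. Uniqueness in law holds for every $p\in(0,1]$. In fact it holds for a large class of merely continuous noise coefficients.
2. If $\psi=0$, pathwise uniqueness holds for all $p>p_0$, where $p_0$ is strictly smaller than the Mytnik–Perkins exponent $3/4$.
3. If $\psi\ne0$ and $u_0=0$, pathwise uniqueness fails and no strong solution exists for every $p<3/4$. This is sharp.

The first two results answer questions of Burdzy, Mueller and Perkins.

## 1. Introduction

Consider
$$\partial_tu=\tfrac12\partial_x^2u+\sigma(u)\dot W+\psi,\qquad u\ge0,\qquad u(0,\cdot)=u_0, \tag{1}$$
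in the setting of Burdzy, Mueller and Perkins [BMP]. Let $C_{rap}$ be the space of continuous $f$ with $\sup_xe^{\lambda|x|}|f(x)|<\infty$ for all $\lambda$. The initial function $u_0\in C^+_{rap}$ is deterministic, and the immigration rate satisfies $0\le\psi\in C_c^1(\mathbb R)$. A *solution* is an adapted process with paths in $C(\mathbb R_+,C^+_{rap})$ that satisfies (1) when tested against $C_c^\infty(\mathbb R)$. We write $(1_p)$ for the case $\sigma(z)=z^p$, $0<p\le1$.

### Previous results

**Signed solutions.** Pathwise uniqueness holds for $p$-Hölder coefficients if $p>3/4$ (Mytnik and Perkins [MP]) or $p=3/4$ (Li, Xiong and Yang [LXY1]). In particular, by [LXY1, Theorem 1.2], $(1_p)$ has a pathwise unique strong solution for $p\in[3/4,1]$. For $\sigma(z)=|z|^p$ with $p<3/4$, uniqueness fails among signed solutions (Mueller, Mytnik and Perkins [MMP1]).

**Non-negative solutions, pathwise.** With $\psi\ne0$ and $u_0=0$, pathwise uniqueness fails for $p<1/2$ [BMP] and for $p=1/2$ (Chen [C]). With $\psi=0$ it fails for $p=1/2$ and a suitable $u_0$ (Li and Sun [LS]). To our knowledge, nothing was known for any $p\in(1/2,3/4)$.

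**Uniqueness in law.** This is classical for $p=1/2$. Mytnik [M] proved it for $1/2<p<1$ by duality. Li, Xiong and Yang [LXY2] proved it for coefficients $\sqrt{zG(x,z)}$, with $G$ bounded, continuous, positive and locally Lipschitz in $x$. Han [H] treated non-degenerate Hölder coefficients on the torus. None of these results covers $p<1/2$.

Two questions were raised in [BMP]. Does uniqueness in law hold for $p<1/2$? Can the exponent $3/4$ be lowered for non-negative solutions when $\sigma$ fails to be Lipschitz only at $0$?

### New results

**Theorem 1.** Let $\sigma$ be continuous and of at most linear growth, with $\sigma(0)=0$ and $\sigma>0$ on $(0,\infty)$. Suppose that $\sigma$ is non-decreasing near $0$ or, more generally, that
$$\lim_{r\downarrow0}\ \sup_{0<y\le z\le r}\sigma(y)/\sigma(z)=1. \tag{2}$$
Then uniqueness in law holds for (1), for all $u_0$ and $\psi$. In particular it holds for $(1_p)$ for every $p\in(0,1]$.

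**Theorem 2.** There is $p_0<3/4$ such that pathwise uniqueness holds for $(1_p)$ with $\psi=0$, for every $p\in(p_0,1]$ and every $u_0$.

**Theorem 3.** Let $\psi\not\equiv0$ and $u_0=0$. Then pathwise uniqueness holds for $(1_p)$ if and only if $p\ge3/4$. For $p<3/4$, no solution is a measurable function of $W$.

So the answer to the first question is yes. The answer to the second is yes without immigration and no with immigration. The new parts of Theorem 3 are the range $1/2<p<3/4$ and the non-existence of strong solutions throughout $(0,3/4)$.

The $p_0$ given by our proof is very close to $3/4$. We do not decide pathwise uniqueness for $\psi=0$ and $p\le p_0$.

### Methods

Theorem 1 uses a convex comparison principle going back to Cox, Fleischmann and Greven [CFG]. The idea of combining lattice comparison with spatial rescaling comes from [LXY2]. We add a translation in the variable $u$, which lets the coefficient vanish at an arbitrary rate.

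Theorem 2 combines a Tanaka-type inequality, obtained from an obstacle problem, with a power bound on the probability that $u$ is small but positive. For $p=1/2$ that probability was studied by duality in [MMP2].

Theorem 3 decomposes a solution into immigrant clusters, as in [MMP1, C]. We then separate two solutions using only concavity and orthogonality.

### Notation and standard facts

Let $q_t$ be the heat kernel of $\frac12\partial_x^2$ and $P_t$ its semigroup. For a set $I$ write $u_t(I)=\int_Iu(t,x)\,dx$. Facts (F1)–(F3) below are standard; see [S, Sections 2 and 6].

**(F1)** The weak and mild formulations are equivalent. Suppose $|\sigma(z)|\le L(1+|z|)$ and the data are bounded. On $[0,T]\times\mathbb R$, the $L^m(\mathbb P)$ norms of $u$ are bounded, and the stochastic convolution has $L^m(\mathbb P)$ increments $O(|t-s|^{1/4}+|x-y|^{1/2})$. The constants depend only on $m,T,L,\|u_0\|_\infty,\|\psi\|_\infty$.

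A solution of (1) has mean $P_tu_0+\int_0^tP_s\psi\,ds$. Hence, by Hölder's inequality, $\sup_{t\le T}\mathbb Eu(t,x)^m\le Ce^{-\lambda|x|}$ for all $m,\lambda>0$. So smooth time-dependent test functions of exponential growth may be used.

**(F2)** For Lipschitz $\sigma$ on $\mathbb R$ and bounded continuous data there is a unique real-valued solution, and it is monotone in $(u_0,\psi)$. Comparison with the maximum and minimum of the data shows that two solutions with the same noise satisfy
$$\mathbb E|v(t,x)-\hat v(t,x)|\le\|v_0-\hat v_0\|_\infty+t\|\psi-\hat\psi\|_\infty .$$

**(F3)** Solutions of (1) exist if $\sigma$ is continuous and $|\sigma(z)|\le C(z^\gamma+z)$ for some $\gamma\in(0,1]$. The construction is by Lipschitz approximation and tightness. As in [BMP, Section 3], it also applies to finite systems whose coefficients are continuous, obey such a bound in terms of the sum of the components, and vanish when their own component does.

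**(F4)** Under a regular conditional probability given $\mathcal F_\rho$, with $\rho$ a bounded stopping time, $u_{\rho+\cdot}$ has the law of a solution started from $u_\rho$. This is the usual conditioning property of martingale problems.

## 2. Uniqueness in law

Fix $T>0$ and $0\le\phi\in C_c^\infty(\mathbb R)$. Let $f$ be smooth and convex, with bounded derivatives of all positive orders, such that $f(y)=e^{-y}$ for $y\ge-\|\phi\|_1$. Put $F(w)=f(\langle w,\phi\rangle)$.

**Lemma 4.** Let $\tilde\sigma\in C_c^\infty(\mathbb R)$, and let $v$ be the real-valued solution with coefficient $\tilde\sigma$ and data $(u_0,\psi)$. Let $g$ be bounded and predictable, and let $U$ be the mild solution of
$$\partial_tU=\tfrac12\partial_x^2U+g\dot W+\psi,\qquad U_0=u_0 .$$
If $g^2\le\tilde\sigma(U)^2$ a.e., then $\mathbb EF(U_T)\le\mathbb EF(v_T)$. The same holds with both inequalities reversed.

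*Proof.* Put $a=\tilde\sigma^2$ and $\Lambda=h\mathbb Z\cap[-1/h,1/h]$, where $h\le1$. Let $A$ generate the random walk that jumps to each neighbour at rate $1/(2h^2)$ and is killed on leaving $\Lambda$. For $t\le T$, the kernel $Q_t=e^{tA}$ satisfies
$$Q_t(i,k)\le Cht^{-1/2},\qquad\sum_kQ_t(i,k)e^{-|k|}\le Ce^{-|i|}. \tag{3}$$
On $\mathbb R^\Lambda$ define
$$\mathcal L=\sum_i\big((Az)_i+\psi(i)\big)\partial_i+\frac1{2h}\sum_ia(z_i)\partial_i^2,\qquad F^h(z)=f\Big(h\sum_i\phi(i)z_i\Big),$$
and let $V(t,\cdot)=e^{t\mathcal L}F^h$. The associated SDE has smooth coefficients with bounded derivatives. So, for fixed $h$, $V$ is smooth and its spatial derivatives are bounded for $t\le T$.

Differentiating the backward equation twice shows that $H_{ij}=h^{-2}\partial_i\partial_jV$ solves
$$\partial_tH_{ij}=\Big(\mathcal L+\frac{a'(z_i)\partial_i+a'(z_j)\partial_j}{2h}\Big)H_{ij}+\sum_k(A_{ik}H_{kj}+A_{jk}H_{ik})+1_{\{i=j\}}\frac{a''(z_i)}{2h}H_{ij},$$
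with initial value $f''\phi(i)\phi(j)\ge0$. Apart from the last term, the operator generates a Markov process in $(z,i,j)$. Its last two coordinates are independent killed walks $I,J$. With $K=\|a''\|_\infty/2$, the Feynman–Kac formula gives
$$0\le H_{ij}(t,z)\le\bar H_{ij}(t):=\|f''\|_\infty\,\mathbb E_{i,j}\Big[\phi(I_t)\phi(J_t)\exp\Big(\frac Kh\int_0^t1_{\{I_s=J_s\}}ds\Big)\Big].$$
By Duhamel's formula,
$$\bar H_{ii}(t)=\|f''\|_\infty(Q_t\phi)(i)^2+\frac Kh\int_0^t\sum_kQ_{t-s}(i,k)^2\bar H_{kk}(s)\,ds .$$
So by (3), $D(t)=\max_ie^{|i|}\bar H_{ii}(t)$ satisfies $D(t)\le C+C\int_0^t(t-s)^{-1/2}D(s)\,ds$. Gronwall's lemma yields
$$0\le H_{ii}(t,z)\le Ce^{-|i|},\qquad\text{uniformly in }h,\ z\text{ and }t\le T. \tag{4}$$

Let $C_i=[i-h/2,i+h/2)$. Define $U^h$ by $U_0^h=u_0|_\Lambda$ and
$$dU^h(i)=\big((AU^h)(i)+\psi(i)\big)dt+h^{-1}\int_{C_i}g(t,x)\,W(dt,dx).$$
Extend $U^h$ and $h^{-1}Q_s$ to be constant on cells. By the local central limit theorem and (3), $h^{-1}Q_s(x,y)\to q_s(x-y)$ for each $x$, both in $L^1(dy)$ for each $s>0$ and in $L^2([0,T]\times\mathbb R,ds\,dy)$. Since $g$ is bounded, $U^h(t,x)\to U(t,x)$ in $L^2(\mathbb P)$, with uniformly bounded second moments.

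The coordinates of $U^h$ have orthogonal martingale parts, so Itô's formula gives
$$\mathbb EF^h(U^h_T)-V(T,U_0^h)=\frac12\,\mathbb E\int_0^T\sum_iH_{ii}(T-t,U_t^h)\int_{C_i}\big(g^2-a(U^h)\big)\,dx\,dt .$$
By (4) and dominated convergence, replacing $a(U^h)$ by $a(U)$ changes the right side by $o(1)$. Taking $U=v$ shows that $V(T,U^h_0)\to\mathbb EF(v_T)$. For general $U$, both claims now follow from $H_{ii}\ge0$. ∎

**Proof of Theorem 1.** Fix $R>\|u_0\|_\infty$ and $\lambda\in(1,2)$. There is $\varepsilon\in(0,\lambda-1)$ such that
$$\sigma(z)\le\lambda^{1/4}\sigma(z+\varepsilon)\qquad(0\le z\le R).$$
This follows from (2) near $0$, and from continuity and positivity elsewhere.

Choose $\sigma_-\in C_c^\infty(0,\infty)$ with $0\le\sigma_-\le\sigma$, and with $\sigma_-\ge\lambda^{-1/4}\sigma$ on $[\varepsilon,R+1]$. Extend it by zero and put $\sigma_+=\lambda^{1/2}\sigma_-(\cdot+\varepsilon)$. Then
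$$\sigma_-\le\sigma\le\sigma_+\quad\text{on }[0,R].$$
Let $v^\pm$ be the solutions with coefficients $\sigma_\pm$ and data $(u_0,\psi)$.

Let $u$ be any solution of (1), and let $\rho=\inf\{t:\|u_t\|_\infty\ge R\}$. Let $U^\pm$ equal $u$ until time $\rho$ and then evolve with coefficient $\sigma_\pm$. Since $\sigma_\pm(-1)=0$, we have $U^\pm\ge-1$ by (F2), and so $0\le F(U^\pm_T)\le e^{\|\phi\|_1}$. Lemma 4 applied to $U^\pm$ gives
$$\mathbb EF(v_T^-)-e^{\|\phi\|_1}\mathbb P(\rho\le T)\le\mathbb EF(u_T)\le\mathbb EF(v_T^+)+e^{\|\phi\|_1}\mathbb P(\rho\le T). \tag{5}$$

By the scaling of white noise,
$$\hat v(t,x)=\varepsilon+v^+(t/\lambda^2,x/\lambda)$$
solves the equation with coefficient $\sigma_-$, initial value $\varepsilon+u_0(\cdot/\lambda)$ and immigration $\lambda^{-2}\psi(\cdot/\lambda)$. Realize $\hat v$ and $v^-$ with the same noise. Then
$$\mathbb E|v^+(T,x)-v^-(T,x)|\le\varepsilon+\mathbb E|(\hat v-v^-)(\lambda^2T,\lambda x)|+\mathbb E|v^-(\lambda^2T,\lambda x)-v^-(T,x)| .$$
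As $\lambda\downarrow1$, the second term tends to $0$ by (F2). The third tends to $0$ locally uniformly in $x$ by (F1), because the growth constant of $\sigma_-$ is at most that of $\sigma$. Hence $\mathbb EF(v^+_T)-\mathbb EF(v_T^-)\to0$.

Apply (5) to two solutions, let $\lambda\downarrow1$, and then let $R\to\infty$. The two solutions have the same value of $\mathbb Ee^{-\langle u_T,\phi\rangle}$. So the law of $u_T$ is determined for every $T$ and every $u_0$. By (F4) and the standard conditioning argument [EK, Theorem 4.4.2], the law of the process is determined. ∎

## 3. Solutions near their zeros

In this section $u$ solves $(1_p)$ with $p\in[1/2,3/4]$, and
$$\alpha=\frac1{2-2p}\in[1,2].$$

Fix $(t,x)$ with $t>0$. We zoom in on this point. For $s\ge0$ set
$$\tau=te^{-s},\qquad\mathcal G_s=\mathcal F_{t-\tau},\qquad\tilde u_s(y)=\tau^{-\alpha/2}u(t-\tau,x+\sqrt\tau\,y).$$
For a smooth, exponentially decaying $k$, the equation and the identity $\alpha(1-p)=1/2$ give
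$$d\langle\tilde u_s,k\rangle=\tfrac12\langle\tilde u_s,k''+yk'+(1+\alpha)k\rangle\,ds+\tau^{1-\alpha/2}\langle\psi(x+\sqrt\tau\,\cdot),k\rangle\,ds+dN_s. \tag{6}$$
Here $N$ is a continuous martingale with $d\langle N\rangle_s=\langle\tilde u_s^{2p},k^2\rangle\,ds$.

Take $k=1/\cosh$ and define
$$S_s=\langle\tilde u_s,k\rangle,\qquad Z_s=\langle\tilde u_s,q_1\rangle\le CS_s .$$

**Lemma 5.** There is an absolute constant $C_0\ge1$ with the following property. For each $B\ge1$ there are $\kappa\in(0,1/2)$ and a function $f$, both depending only on $B$, such that $2\kappa y\le f(y)\le y$ and the drift of $f(S_s)$ is at most
$$\big(-\kappa+3\cdot1\{S_s\ge B,\ C_0Z_s\ge B\}\big)f(S_s)+\pi\|\psi\|_\infty\tau^{1-\alpha/2}.$$

*Proof.* Since $k''\le k$ and $k'=-k\tanh$,
$$\tfrac12\big(k''+yk'+(1+\alpha)k\big)\le\big(2-\tfrac12y\tanh y\big)k\le-k+3k1_{[-7,7]}.$$
Put $S^\circ=\int_{-7}^7\tilde uk$. Apart from immigration, the drift of $S$ is at most $-S+3S^\circ$. When $S^\circ>S/6$ we have $S\le C_0Z$. In that case Jensen's inequality on $[-7,7]$ also gives $d\langle N\rangle/ds\ge c_0S^{2p}$. The constants $c_0,C_0$ are absolute.

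Define
$$f(0)=0,\qquad f'(y)=\exp\big(-L\sqrt{y\wedge B}\big),\qquad L=12\sqrt B/c_0,\qquad\kappa=\tfrac12e^{-L\sqrt B}.$$
Then $f$ is concave, $f'$ is absolutely continuous, and $2\kappa f(y)\le yf'(y)\le f(y)$. Apply the Itô–Tanaka formula. Since $f'\le1$ and $\int k=\pi$, immigration contributes at most the last term in the statement. The remaining drift is bounded in three cases.

- If $S^\circ\le S/6$, it is at most $-Sf'(S)/2\le-\kappa f(S)$.
- If $S^\circ>S/6$ and $S<B$, it is at most
$$2Sf'+\tfrac12c_0S^{2p}f''=Sf'(S)\big(2-3\sqrt B\,S^{2p-3/2}\big)\le-Sf'(S)\le-\kappa f(S).$$
- If $S^\circ>S/6$ and $S\ge B$, then $C_0Z\ge B$, and the drift is at most $2Sf'(S)\le2f(S)$. ∎

The first consequence is that, for $p<3/4$, immigration does not fill in the zero set.

**Proposition 6.** Let $1/2\le p<3/4$ and $u_0=0$. There are $\beta\in(0,2-\alpha)$, $t_*>0$ and $C$, depending only on $p$ and $\psi$, with the following property. For each $t\in(0,t_*]$ and each $x$, there is $G\in\mathcal F_t$ with $\mathbb P(G)\ge1/2$ and
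$$\mathbb E\big[u_t([x-\ell,x+\ell]);G\big]\le C\ell^{1+\alpha+\beta}\qquad(0<\ell\le1).$$

*Proof.* Use Lemma 5 with $B=1$. Let $b=\min(\kappa,(2-\alpha)/4)$ and $\zeta=\inf\{s:S_s\ge1\}$. We have $S_0=0$, and before time $\zeta$ the drift of $\tau^{-b}f(S_s)$ is at most $C\tau^{1-\alpha/2-b}$. Hence
$$\mathbb E\big[(\tau^{-b}f(S))_{s\wedge\zeta}\big]\le Ct^{1-\alpha/2-b}\qquad\text{for all }s.$$
For $t\le1$ it follows that $\mathbb P(\zeta<\infty)\le Ct^{1-\alpha/2}$ and $\mathbb E[S_s;\zeta>s]\le C\tau^b$. Take $G=\{\zeta=\infty\}$, $\beta=2b$ and $t_*$ small.

If $\ell^2\le t$, choose $s$ with $\tau=\ell^2$. Since $P_11_{[-1,1]}\le Ck$,
$$\mathbb E\big[u_t([x-\ell,x+\ell])\mid\mathcal G_s\big]\le C\ell^{1+\alpha}S_s+C\ell^3.$$
Integrate this over $\{\zeta>s\}\supset G$. If $\ell^2>t$, use $\mathbb Eu_t([x-\ell,x+\ell])\le Ct\ell\le C\ell^3$. In both cases the claim follows, since $1+\alpha+\beta<3$. ∎

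The second consequence is that, without immigration, small positive values are polynomially rare. It is essential that the exponent does not depend on $p$.

**Proposition 7.** There is an absolute constant $\theta\in(0,1/2)$ such that, for $p\in[1/2,3/4]$ and $\psi=0$,
$$\int_0^T\!\!\int_{\mathbb R}\mathbb P\big(r<u(t,x)\le2r\big)\,dx\,dt\le C(T,u_0)\,r^\theta\qquad(r>0).$$

*Proof.* The constants in Steps 1–3 are absolute.

*Step 1: a variance bound.* We claim that, for any $u_0$,
$$\operatorname{Var}u(1,0)\le C\big(1+P_1u_0(0)\big)^{2p}. \tag{7}$$
Put $m(t,x)=P_t(1+u_0)(x)$. The product $q_{t-s}(x-y)q_s(y-z)$ equals $q_t(x-z)$ times a Gaussian density in $y$ with variance $s(t-s)/t$. So Minkowski's inequality gives
$$\int q_{t-s}(x-y)^2m(s,y)^2dy\le\big(s^{-1/2}+(t-s)^{-1/2}\big)m(t,x)^2. \tag{8}$$
Let $\Gamma(t)=\sup_x\mathbb E[1+u(t,x)^2]/m(t,x)^2$, which is locally bounded by (F1). The mild equation and $u^{2p}\le1+u^2$ give
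$$\Gamma(t)\le1+\int_0^t\big(s^{-1/2}+(t-s)^{-1/2}\big)\Gamma(s)\,ds .$$
By Hölder's inequality, $\Gamma(t)^3\le C+C\int_0^t\Gamma^3$ on $[0,1]$. So $\Gamma\le C$ there, and
$$\operatorname{Var}u(1,0)\le C\int_0^1\!\!\int q_{1-s}(y)^2m(s,y)^{2p}\,dy\,ds .$$
Jensen's inequality for the finite measure $q_{1-s}(y)^2dy\,ds$, together with (8), gives (7).

*Step 2: visits to large values.* Return to the fixed point $(t,x)$, and put
$$M_s=\tau^{\alpha/2}Z_s=\mathbb E[u(t,x)\mid\mathcal G_s].$$
With $\psi=0$, equation $(1_p)$ is invariant under $u\mapsto\tau^{-\alpha/2}u(\tau\,\cdot,\sqrt\tau\,\cdot)$. Let $\rho$ be a $(\mathcal G_s)$-stopping time. By (F4) and (7), on $\{\rho<\infty,\ Z_\rho\ge1\}$,
$$\mathbb E\big[(u(t,x)/M_\rho-1)^2\mid\mathcal G_\rho\big]\le CZ_\rho^{2p-2}\le CZ_\rho^{-1/2}. \tag{9}$$
By Jensen's inequality, the same holds with $M_{\rho+1}$ in place of $u(t,x)$. Since $e^{\alpha/2}\ge e^{1/2}>3/2$, Chebyshev's inequality gives
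$$\mathbb P\big(Z_{\rho+1}<\tfrac32Z_\rho\mid\mathcal G_\rho\big)\le CZ_\rho^{-1/2}.$$
Let $\chi(z)=(z\vee K)^{-1/2}$. If $K\ge4$ is a large enough absolute constant, then on $\{Z_\rho\ge K\}$,
$$\mathbb E[\chi(Z_{\rho+1})\mid\mathcal G_\rho]\le\big(\sqrt{2/3}+CK^{-1/2}\big)\chi(Z_\rho)\le0.9\,\chi(Z_\rho).$$

Define $\rho_0=\inf\{s\ge0:Z_s\ge K\}$ and $\rho_{j+1}=\inf\{s\ge\rho_j+1:Z_s\ge K\}$. By continuity of $Z$, we have $\chi(Z_{\rho_{j+1}})=\chi(Z_{\rho_j+1})$ whenever $\rho_{j+1}<\infty$. Therefore
$$\mathbb E\big[Z_{\rho_j}^{-1/2};\rho_j<\infty\big]\le0.9^j. \tag{10}$$

*Step 3: a pointwise bound.* Let $r\le\min(1,t^{\alpha/2})$. Let $n\ge0$ be the value of $s$ at which $\tau^{\alpha/2}=r$, and put $\mathcal A=\{r<u(t,x)\le2r\}$.

On $\{\rho_j\le n\}$ we have $M_{\rho_j}\ge4r$. So (9) and (10) give
$$\mathbb P(\mathcal A,\ \rho_j\le n)\le C\,0.9^j.$$

By Lemma 5 with $B=C_0K$, the non-negative process
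$$f(S_s)\exp\Big(\kappa s-3\int_0^s1_{\{Z_{s'}\ge K\}}ds'\Big)$$
is a supermartingale. On $\{\rho_j>n\}$, the integral up to time $n$ is at most $j$. Hence
$$\mathbb P(\mathcal A,\ \rho_j>n)\le\mathbb E[u(t,x)/r;\rho_j>n]=\mathbb E[Z_n;\rho_j>n]\le CS_0e^{3j-\kappa n}.$$
With $j=\lfloor\kappa n/6\rfloor$ and $c=\kappa/60$, the two bounds give $\mathbb P(\mathcal A)\le C(1+S_0)e^{-cn}$.

*Step 4: integration.* We have $S_0\le\pi\|u_0\|_\infty t^{-\alpha/2}$ and $e^{-n}=r^{2/\alpha}/t\le r/t$. So for $t\le T$ and $r\le1$,
$$\mathbb P(\mathcal A)\le C(T,u_0)\min(1,t^{-2}r^c).$$
This is trivially true in the omitted case $t^{\alpha/2}<r$. Markov's inequality also gives $\mathbb P(\mathcal A)\le Ce^{-|x|}/r$.

Use the first bound for $|x|\le2\log(1/r)$ and the second elsewhere. The integral is then at most $Cr^{c/2}\log(1/r)+Cr\le Cr^{c/3}$. For $r>1$ the second bound suffices. Take $\theta=c/3$. ∎

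## 4. Pathwise uniqueness below 3/4

**Proposition 8.** Let $u,v$ solve $(1_p)$ with the same data and the same noise. Then
$$\mathbb E\|u_T-v_T\|_1\le\liminf_{\delta\downarrow0}\ \tfrac12\delta^{2p-3}\,\mathbb E\int_0^T\!\!\int(u^p-v^p)^2\,1_{\{|u-v|\le2\delta\}}\,dx\,dt .$$

*Proof.* Fix $\delta>0$ and put $\ell=\frac12\delta^{2-2p}$. Give $H^1(\mathbb R)$ the norm
$$\|\phi\|_\circ^2=\delta\int(\phi^2+\ell^2\phi'^2),$$
and let $\|\cdot\|_*$ be the dual norm on $H^{-1}$. The Green function of $\delta(1-\ell^2\partial_x^2)$ is $e^{-|x-y|/\ell}/(2\delta\ell)$. So for $g\in L^2$ and a spatial white noise $\zeta$,
$$\mathbb E\|g\zeta\|_*^2=\|g\|_2^2/(2\delta\ell). \tag{11}$$
We approximate the $L^1$ norm by
$$\Phi(w)=\sup\big\{\langle w,\phi\rangle-\tfrac12\|\phi\|_\circ^2:\ \phi\in H^1,\ |\phi|\le1\big\}.$$

*Step 1: the obstacle problem.* For $w\in L^2$ there are $\phi\in H^2$ and $\mu\in L^2$ such that
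$$w=\delta(\phi-\ell^2\phi'')+\mu,\qquad|\phi|\le1,\qquad\mu\phi=|\mu|,\qquad\|\phi\|_{H^2}\le C_\delta\|w\|_2. \tag{12}$$
We recall the classical penalization argument. By convex minimization, solve $w=\delta(\phi_n-\ell^2\phi_n'')+\mu_n$, where $\mu_n=n\operatorname{sgn}(\phi_n)(|\phi_n|-1)^+$. Testing against $\mu_n$ gives $\|\mu_n\|_2\le\|w\|_2$. Along a subsequence, $\mu_n\to\mu$ weakly in $L^2$, and $\phi_n\to\phi$ weakly in $H^2$ and locally uniformly. In the limit $|\phi|\le1$, $\mu\le0$ on $\{\phi<1\}$, and $\mu\ge0$ on $\{\phi>-1\}$. This proves (12).

If $|\phi+\eta|\le1$, then $\mu\eta=-|\mu\eta|$. So for $k\in H^{-1}$,
$$\langle w+k,\phi+\eta\rangle-\tfrac12\|\phi+\eta\|_\circ^2=\langle w+k,\phi\rangle-\tfrac12\|\phi\|_\circ^2+\langle k,\eta\rangle-\int|\mu\eta|-\tfrac12\|\eta\|_\circ^2 .$$
Taking $k=0$ shows that $\phi$ is the unique maximizer for $w$. As a Hilbert space projection onto a closed convex set, it depends continuously on $w$ in $H^1$. For general $k$ the identity gives
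$$\Phi(w+k)\le\Phi(w)+\langle k,\phi\rangle+\tfrac12d_\mu(k)^2,\qquad d_\mu(k):=\inf_{|\mu'|\le|\mu|}\|k-\mu'\|_* . \tag{13}$$

Finally, $\phi''=0$ a.e. on $\{|\phi|=1\}$, so $\mu\phi''=0$ a.e. Therefore
$$\langle w,\phi''\rangle=-\delta\|\phi'\|_2^2-\delta\ell^2\|\phi''\|_2^2. \tag{14}$$

*Step 2: an Itô inequality.* Let $w=u-v$ and $g=u^p-v^p$. By (F1), both are continuous in $t$ as elements of $L^2(\Omega\times\mathbb R)$. Fix $t$, and let $(\phi,\mu)$ correspond to $w_t$. We apply (13) to
$$k_h=w_{t+h}-w_t=(P_h-1)w_t+\int_t^{t+h}\!\!\int q_{t+h-s}(\cdot-y)g(s,y)\,W(ds,dy).$$

The stochastic integral is conditionally centred. So, by the $H^2$ bound in (12) and dominated convergence,
$$h^{-1}\mathbb E\langle k_h,\phi\rangle\to\tfrac12\mathbb E\langle w_t,\phi''\rangle\qquad(h\downarrow0).$$

Let $\zeta_h=h^{-1/2}(W_{t+h}-W_t)$, a spatial white noise independent of $\mathcal F_t$. Then
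$$\mathbb E\|h^{-1/2}k_h-g_t\zeta_h\|_*^2\to0.$$
For the term $(P_h-1)w_t$, this holds because the Fourier multiplier $h^{-1}(1-e^{-h\xi^2/2})^2/(1+\ell^2\xi^2)$ is uniformly bounded and tends to $0$. For the stochastic term it follows from Itô's isometry, the continuity of $g$, and the convergence of $q_s$ to the unit point mass in $H^{-1}$.

We have $h^{-1}d_\mu(k_h)^2=d_{\mu/\sqrt h}(k_h/\sqrt h)^2$. Each function $d_{\mu/\sqrt h}$ is $1$-Lipschitz and bounded by $\|\cdot\|_*$. So, in computing the limit of the expectation, we may replace $k_h/\sqrt h$ by $g_t\zeta$, where $\zeta$ is a fixed white noise independent of $\mathcal F_t$.

As $h\downarrow0$, $d_{\mu/\sqrt h}$ decreases to the distance from the closure of $L^2(\{\mu\ne0\})$ in $H^{-1}$. This closure a.s. contains $g_t1_{\{\mu\ne0\}}\zeta$, as one sees by expanding $\zeta$ in an orthonormal basis. So the limiting distance of $g_t\zeta$ is at most $\|g_t1_{\{\mu=0\}}\zeta\|_*$.

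Combining this with (11), (13) and (14), the upper right Dini derivative satisfies
$$D^+\mathbb E\Phi(w_t)\le\mathbb E\int\Big(-\frac{\delta\ell^2}2\phi''^2+\frac{g_t^2}{4\delta\ell}1_{\{\mu=0\}}\Big)dx. \tag{15}$$

*Step 3: absorption.* On $\{\mu=0,\ |w_t|>2\delta\}$, (12) gives $\delta\ell^2|\phi''|\ge|w_t|/2$. On the same set, $2\ell g_t^2\le\delta^{2-2p}|w_t|^{2p}\le w_t^2$. Hence
$$\frac{\delta\ell^2}2\phi''^2\ge\frac{w_t^2}{8\delta\ell^2}\ge\frac{g_t^2}{4\delta\ell}$$
there, and (15) yields
$$D^+\mathbb E\Phi(w_t)\le\tfrac12\delta^{2p-3}\,\mathbb E\int g_t^21_{\{|w_t|\le2\delta\}}dx\qquad\text{for every }t.$$
The right side is bounded on $[0,T]$, and $t\mapsto\mathbb E\Phi(w_t)$ is continuous and vanishes at $0$. So this inequality can be integrated over $[0,T]$.

For each fixed $\phi\in C_c^\infty$ we have $\|\phi\|_\circ\to0$ as $\delta\downarrow0$. Hence $\liminf_{\delta\downarrow0}\Phi(w_T)\ge\|w_T\|_1$, and Fatou's lemma completes the proof. ∎

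**Proof of Theorem 2.** Let $p_0=(3-\theta)/4$, with $\theta$ from Proposition 7. By [MP] we may assume $p_0<p\le3/4$. Let $u,v$ be solutions with the same data and noise, and put $z=u\vee v$. Where $|u-v|\le2\delta$ and $z>0$,
$$|u^p-v^p|\le\min(z^p,\,2\delta z^{p-1}).$$
Split according to $2^j\delta<z\le2^{j+1}\delta$, $j\in\mathbb Z$, and apply Proposition 7 to $u$ and to $v$. This gives
$$\mathbb E\int_0^T\!\!\int(u^p-v^p)^21_{\{|u-v|\le2\delta\}}\le C\delta^{2p+\theta}\sum_{j\in\mathbb Z}2^{j\theta}\min\big(2^{2pj},2^{(2p-2)j}\big).$$
The sum is finite because $\theta<1/2\le2-2p$. Since $4p-3+\theta>0$, Proposition 8 gives $u_T=v_T$ a.s. for every $T$. By continuity, $u$ and $v$ are indistinguishable. ∎

## 5. Non-uniqueness with immigration

We now prove Theorem 3. The range $p\ge3/4$ is covered by [LXY1], and pathwise non-uniqueness for $p<1/2$ is [BMP, Theorem 2]. In Steps 1–6 we assume $1/2\le p<3/4$ and put $\nu=(1+\alpha)/2\in[1,3/2)$. Constants depend only on $p$ and $\psi$.

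We compare an exact solution $Y$ with a process $X$ that receives its immigration at discrete times. A fixed fraction of this immigration lands at points where $Y$ is small in the sense of Proposition 6. We show that the descendants of that mass stay separated from $Y$.

### Step 1: construction

Let $T>0$ be small and let $N\in\mathbb N$. Put $\varepsilon=T/(2N)$ and $t_k=2^{-k}T$. Choose $n$ with $t_n\le\varepsilon^4$, and put $\ell_0=\sqrt{t_n}/8$. Write $\psi$ as a sum of at most $C/\ell_0$ continuous non-negative pieces, each supported in an interval of radius $\ell_0$.

A *label* $i$ consists of a piece and a birth time $s_i\in\{\varepsilon,2\varepsilon,\dots,T\}$. Its cluster $\xi^i$ is zero before time $s_i$, and equals $\varepsilon$ times its piece at time $s_i$. Put $X=\sum_i\xi^i$ and $Y_0=0$. Between birth times, let
$$\partial_t\xi^i=\tfrac12\partial_x^2\xi^i+X^{p-1}\Big(\xi^i\dot W+\sum_{j\ne i}\sqrt{\xi^i\xi^j}\,\dot W^{ij}\Big),\qquad\partial_tY=\tfrac12\partial_x^2Y+Y^p\dot W+\psi .$$
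Here $W$ and $(W^{ij})_{i<j}$ are independent white noises, and $W^{ji}=-W^{ij}$.

The coefficients of $\xi^i$, set to zero when $X=0$, are continuous. They are bounded by $X^p$ and vanish when $\xi^i=0$. So the system has a non-negative solution by (F3).

The noise term of $X$ is $X^p\dot W$. The noise of $\xi^i$ is white, with variance density
$$X^{2p-1}\xi^i\ge(\xi^i)^{2p}. \tag{16}$$

Let $\rho$ be the first time at which $Y_t(\mathbb R)\ge T^{-3}$. By Doob's inequality, $\mathbb P(\rho\le T)\le CT^4$.

With $\beta$ from Proposition 6, choose $\eta>0$ so small that
$$(\tfrac12-\eta)(1+\alpha+\beta)=\nu+2c\quad\text{for some }c>0 .$$
Then $c<1/4$. Define
$$R_k=t_k^{1/2-\eta},\qquad e_k=R_k^{1+\alpha+\beta}=t_k^{\nu+2c}.$$
We take $T\le t_*$ so small that $4R_0\le1$. Note that $t_kR_k\le R_k^3\le e_k\le t_k$.

Call a quantity *negligible* if it is at most $Ct_k^{-C}\exp(-t_k^{-2\eta}/C)$. Gaussian tails at distances of order $R_k$ and times at most $t_k$ are negligible. A negligible quantity is $O(e_k)$, and it remains negligible after multiplication by $T^{-3}\le t_k^{-3}$.

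Call a label *early* if $s_i\le T/2$. In Steps 2–4 we fix an early label and drop its index. We translate space and time so that it is born at time $0$ in $[-\ell_0,\ell_0]$, and we read $\rho$ on the translated clock.

Let $G\in\mathcal F_0$ be the event given by Proposition 6 for $Y$ at this birth point. The mass $m_s=\xi_s(\mathbb R)$ is a martingale, and $m_0$ is deterministic. For $0\le k\le n$ put
$$\tau_k=2^{-k}(T-s_i)\in[t_k/2,t_k],\qquad I_k=[-R_k,R_k],\qquad A_k=2I_k\setminus I_k,\qquad G_k=G\cap\{\rho>\tau_k\}.$$
Since $\ell_0\le R_k/8$ and $\mathbb E\xi_s=P_s\xi_0$,
$$\mathbb E\,\xi_s(\mathbb R\setminus\tfrac14I_k)\le m_0\times\text{negligible}\qquad(s\le\tau_k). \tag{17}$$

### Step 2: survival

We claim that
$$\mathbb P(m_{\tau_k}>0)\le Cm_0t_k^{-\nu}. \tag{18}$$
Write $\tau=\tau_k$ and $\omega(x)=\cosh(x/\sqrt\tau)$. The process $M_s=e^{-s/(2\tau)}\langle\xi_s,\omega\rangle$ is a non-negative martingale with $M_0\le2m_0$. For $p>1/2$, Hölder's inequality gives
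$$\langle\xi,\omega\rangle^{2p}\le\langle\xi^{2p},\omega^2\rangle\Big(\int\omega^{-\frac{2-2p}{2p-1}}\Big)^{2p-1}\le C\tau^{p-1/2}\langle\xi^{2p},\omega^2\rangle .$$
For $p=1/2$ the resulting bound is immediate, since $\omega\ge1$. With (16) we obtain $d\langle M\rangle_s\ge C^{-1}\tau^{1/2-p}M_s^{2p}\,ds$ on $[0,\tau]$.

Write $M$ as a time change of a Brownian motion $B$ started at $M_0$, and let $T_0$ be the first zero of $B$. If $m_\tau>0$, then
$$\int_0^{T_0}B_s^{-2p}ds\ge C^{-1}\tau^{3/2-p}.$$
The integral is the extinction time of the diffusion $dz=z^pdB$ started at $M_0$. The process $z^{1-p}/(1-p)$ is a Bessel process of index $-\alpha$. By the classical formula for its hitting time of zero [GY], the integral has the law of $M_0^{1/\alpha}/(2(1-p)^2\gamma_\alpha)$, where $\gamma_\alpha$ is a Gamma variable of shape $\alpha$. Since $\mathbb P(\gamma_\alpha\le y)\le Cy^\alpha$ and $\alpha(3/2-p)=\nu$, (18) follows.

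### Step 3: orthogonality

We claim that
$$\mathbb E\big[\xi_{\tau_k}(\tfrac14I_k)\,Y_{\tau_k}(A_k);G_k\big]\le Cm_0e_k. \tag{19}$$
Write $R=R_k$ and $\tau=\tau_k$. Choose smooth $[0,1]$-valued functions, each a fixed function of $x/R$, such that:

- $\chi=1$ for $|x|\le R/4$, and $\chi=0$ for $|x|\ge R/2$;
- $\tilde\chi=0$ for $|x|\le R/2$, and $\tilde\chi=1$ for $|x|\ge3R/4$;
- $\zeta=1$ on $A_k$, and $\zeta$ is supported in $\{7R/8\le|x|\le3R\}$.

For $s\le\tau$ put
$$a_s=\langle\xi_s,\chi\rangle,\qquad b_s=\langle Y_s,\tilde\chi P_{\tau-s}\zeta\rangle .$$
These processes have zero covariation, because $\chi\tilde\chi=0$ and all the noises are white.

The drift of $a$ is $\frac12\langle\xi_s,\chi''\rangle$. By (17), its expected absolute value is at most $m_0$ times a negligible quantity. Also $\mathbb Ea_s\le m_0$.

Before time $\rho$ we have $b_s\le T^{-3}$. The function
$$(\partial_s+\tfrac12\partial_x^2)(\tilde\chi P_{\tau-s}\zeta)=\tilde\chi'P_{\tau-s}\zeta'+\tfrac12\tilde\chi''P_{\tau-s}\zeta$$
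is uniformly negligible, because the supports of $\tilde\chi'$ and $\zeta$ are at least $R/8$ apart. Immigration contributes at most $CR$ to the drift of $b$. So before $\rho$ this drift is at most $CR$ plus a negligible quantity.

On $\{\rho>0\}$ we have $b_0\le Y_0(4I_k)+Ce_k$. Hence $\mathbb E[b_0;G,\rho>0]\le Ce_k$ by Proposition 6. The product rule now gives
$$\mathbb E[a_{\tau\wedge\rho}b_{\tau\wedge\rho};G,\rho>0]\le Cm_0(e_k+\tau R)\le Cm_0e_k,$$
which implies (19).

### Step 4: overlap

Define
$$J_k=\mathbb E\big[m_{\tau_k}\wedge Y_{\tau_k}(I_k);G_k\big].$$
Let $1\le k\le n$. We have $\tau_{k-1}=2\tau_k$ and $R_{k-1}\le\sqrt2R_k$. So on $G_k$,
$$\mathbb E[Y_{\tau_{k-1}}(I_{k-1})\mid\mathcal F_{\tau_k}]\le Y_{\tau_k}(I_k)+Y_{\tau_k}(A_k)+Ce_k .$$
The function $(m,y)\mapsto m\wedge y$ is jointly concave, and it is subadditive in $y$. Since $G_{k-1}\subset G_k$, the conditional Jensen inequality gives
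$$J_{k-1}\le J_k+\mathbb E[m_{\tau_k}\wedge Y_{\tau_k}(A_k);G_k]+Ce_k\,\mathbb P(m_{\tau_k}>0).$$
This step needs no information about the correlation between $\xi$ and $Y$.

At time $\tau_k$,
$$m\wedge Y(A_k)\le\xi(\mathbb R\setminus\tfrac14I_k)+1_{\{m>0\}}\sqrt{\xi(\tfrac14I_k)\,Y(A_k)} .$$
By (17)–(19) and the Cauchy–Schwarz inequality,
$$J_{k-1}-J_k\le Cm_0\big(e_k+(e_kt_k^{-\nu})^{1/2}+e_kt_k^{-\nu}\big)\le Cm_0t_k^c .$$
At the smallest scale, conditioning on $\mathcal F_0$ and using Proposition 6 gives
$$J_n\le\mathbb E[Y_0(2I_n);G]+Ce_n\le Ct_n.$$
Summing over $k$,
$$J_0\le Ct_n+Cm_0T^c. \tag{20}$$

### Step 5: summing over clusters

Return to the original coordinates, and let $D=\|X_T-Y_T\|_1$. For an early label $i$, write $G^i$, $J^i$, $I^i$ and $m_0^i$ for its $G$, $J_0$, $I_0$ and initial mass. Let $m^i=\xi^i_T(\mathbb R)$.

Since $\xi_T^i(I^i)\le X_T(I^i)\le Y_T(I^i)+D$,
$$m^i\le m^i\wedge Y_T(I^i)+\xi^i_T(\mathbb R\setminus I^i)+D\,1_{\{m^i>0\}}. \tag{21}$$

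The early labels have total initial mass $T\|\psi\|_1/2$. There are at most $CT/(\varepsilon\ell_0)$ of them, so the terms $Ct_n$ in (20) sum to at most $CT\varepsilon\le CT^2$. Also $\mathbb E[m^i;G^i]=m_0^i\,\mathbb P(G^i)\ge m_0^i/2$.

On $\{\rho>T,\ D\le T^2\}$ we use (21). On the complement we use $\sum_im^i\le X_T(\mathbb R)$, whose second moment is bounded uniformly in $N$ as in (F1). By (17), (18) and (20), summing over early labels,
$$\begin{aligned}\tfrac14T\|\psi\|_1&\le\sum_i\mathbb E[m^i;G^i]\\&\le\sum_i\big(J^i+Cm_0^ie_0+Cm_0^iT^{2-\nu}\big)+C\,\mathbb P(\rho\le T)^{1/2}+C\,\mathbb P(D>T^2)^{1/2}\\&\le CT^{1+c}+C\,\mathbb P(D>T^2)^{1/2}.\end{aligned}$$
Fix $T$ so small that $CT^{1+c}\le T\|\psi\|_1/8$. Then there is $c_1>0$ such that
$$\mathbb P\big(\|X_T-Y_T\|_1\ge T^2\big)\ge c_1\qquad\text{for all }N. \tag{22}$$

### Step 6: passing to the limit

The mild equation for $X$ is
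$$X_t=\sum_{1\le j\le t/\varepsilon}\varepsilon P_{t-j\varepsilon}\psi+\int_0^t\!\!\int q_{t-s}(\cdot-y)X(s,y)^p\,W(ds,dy).$$
As $N\to\infty$, the first term converges in $C_{rap}$ to $\int_0^tP_s\psi\,ds$, uniformly in $t\le T$. The moment bounds in (F1) hold uniformly in $N$. So, by Kolmogorov's criterion, the second term and $Y$ are tight in $C([0,T],C_{rap})$.

As in [S, Section 6] and [BMP, Section 3], any joint limit point of $(X,Y,W)$ consists of two solutions of $(1_p)$ on $[0,T]$, started from $0$ and driven by the same white noise. They extend beyond $T$ by (F3). The event in (22) is closed, so the bound passes to the limit. Thus pathwise uniqueness fails.

### Step 7: no strong solution

Now let $0<p<3/4$. We combine Theorem 1 with an argument of Cherny [Ch]. Let $(u,W)$ be a solution and let $W'$ be an independent white noise. Then
$$W^1=1_{\{u>0\}}W+1_{\{u=0\}}W',\qquad W^2=1_{\{u=0\}}W+1_{\{u>0\}}W'$$
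are independent $(\mathcal F_t)$-white noises, and $u$ is a solution driven by $W^1$. This remains true after all of $W^2$ is added to $\mathcal F_0$. By (F4) and Theorem 1, $u$ is independent of $W^2$. So the law of $(u,W^2)$ is the same for all solutions.

The noise $1_{\{u>0\}}W$ can be recovered from the martingale part of $u$, and $1_{\{u=0\}}W=1_{\{u=0\}}W^2$. Hence the law of $(u,W)$ is also the same for all solutions. If one solution had the form $\Xi(W)$, then every solution would equal $\Xi(W)$. This contradicts pathwise non-uniqueness, and Theorem 3 is proved. ∎
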